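\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb, mathtools, enumitem, hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\zz}{\mathbf{z}}
\newcommand{\PV}{\mbox{\normalfont P.V.}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{On the non-uniqueness of nonlocal helicoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Meeks and Rosenberg, the plane and the helicoid are the only properly embedded, simply connected minimal surfaces in~$\R^3$. We prove that this fails for nonlocal minimal surfaces of every order: the helicoid belongs to a connected family containing a continuum of pairwise non-similar, properly embedded, simply connected examples. The reason is that the interaction between the sheets turns the logarithmic growth of catenoidal perturbations into a decaying oscillation. The same mechanism produces nonlocal minimal surfaces whose components are all bounded, non-affine entire graphs.
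\end{abstract}

\maketitle

\section{Introduction}

\noindent
Nonlocal minimal surfaces were introduced in~\cite{CRS} through the minimization of a fractional perimeter, in which each point of a set interacts with the whole of its complement. For~$\alpha\in(0,1)$, the first variation of this energy at a set~$E\subseteq\R^3$ is the nonlocal mean curvature
$$
H_\alpha[E](X):=\PV\int_{\R^3}\frac{\chi_{\R^3\setminus E}(Y)-\chi_E(Y)}{|X-Y|^{3+\alpha}}\,dY,\qquad X\in\partial E.
$$
We call a set~$E$ with smooth boundary $\alpha$-stationary, and~$\partial E$ an $\alpha$-minimal surface, if~$H_\alpha[E]=0$ on~$\partial E$. No minimality or stability is required. Such sets are also stationary in the viscosity sense of~\cite{CV}.
\medskip

The variational theory has recently advanced a great deal. For every~$\alpha$, stable cones in~$\R^3$ with smooth link are flat~\cite{T}, and the Simons cone is a minimizer~\cite{DPW}. Much less is known about the classification of complete $\alpha$-minimal surfaces in~$\R^3$. The examples include the catenoid and the two-sheeted surface built in~\cite{DDPW} for~$\alpha$ close to~$1$, the helicoid, which is $\alpha$-minimal for all~$\alpha$ by~\cite{CDD}, and the union of concentric spheres found in~\cite{GNT}.

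The known rigidity results suggest that the nonlocal equation is more restrictive than the classical one. Cozzi and Valdinoci~\cite{CV} proved that an $\alpha$-minimal surface with sublinear growth is flat, so that no nonlocal catenoid grows logarithmically. Cozzi and Thompson~\cite{CT} then obtained a half-space theorem which, unlike the classical one, holds in every dimension.

A central classification result of the classical theory is due to Meeks and Rosenberg~\cite{MR}, building on the work of Colding and Minicozzi~\cite{CM}: a properly embedded, simply connected minimal surface in~$\R^3$ is a plane or a helicoid. Both surfaces are $\alpha$-minimal, and the helicoid is quoted in~\cite{CV} as an object which behaves as in the local case. It is thus natural to ask whether they are the only simply connected ones.
\medskip

We show that they are not, for any~$\alpha$. To state the result, we write~$\R^3=\C\times\R$ and consider the screw motions~$S_\theta(x,z):=(e^{i\theta}x,z+\theta)$. We fix a smooth odd function~$\sigma$, positive on~$(0,\infty)$ and equal to~$1$ on~$[1,\infty)$, and a smooth even function~$\zeta\ge0$, with~$\zeta(0)>0$, vanishing outside~$(-1,1)$. We set
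$$
\Xi(t,\theta,a):=S_\theta\big(it+a\zeta(t),\,a\sigma(t)\big)
\qquad\mbox{and}\qquad
\Sigma_f:=\big\{\Xi(t,\theta,f(t)):(t,\theta)\in\R^2\big\}.
$$
Then~$\Sigma_0$ is the helicoid. Away from the axis, and for~$f$ even, $\Sigma_f$ is obtained by lifting one of its two spiral staircases by~$f$ and lowering the other by the same amount.

\begin{theorem}\label{main}
Let~$0<\alpha<\beta<1$ and~$\delta>0$. There exists a compact connected set~$\mathcal F\subset C^{1,\beta}(\R)$ of smooth even functions, containing~$0$ and not reduced to it, with the following properties.
\begin{itemize}[leftmargin=*]
\item For every~$f\in\mathcal F$, the set~$\Sigma_f$ is a smooth, properly embedded $\alpha$-minimal surface diffeomorphic to~$\R^2$, and~$|f(t)|+|f'(t)|\le\delta(1+|t|)^{-1/2}$.
\item For~$f,g\in\mathcal F$, the surfaces~$\Sigma_f$ and~$\Sigma_g$ are similar only if~$g=\pm f$.
\end{itemize}
In particular, there is a continuum of pairwise non-similar, properly embedded, simply connected $\alpha$-minimal surfaces in~$\R^3$ which are neither planes nor helicoids.
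\end{theorem}

The same proof shows that the theorems of~\cite{CV} and~\cite{CT} fail for the individual components of an $\alpha$-minimal surface. For a radial function~$f$ on~$\R^2$, let
$$
G_f:=\Big\{(x,z)\in\R^2\times\R:\ {\rm dist}(z,2\pi\Z)<\frac\pi2+f(x)\Big\},
$$
and let~$J_0$ be the Bessel function of order zero.

\begin{theorem}\label{graphs}
Let~$\alpha\in(0,1)$. There exist~$\xi_0,\varepsilon_0,C>0$ such that, for~$|\varepsilon|\le\varepsilon_0$, the set~$G_{f_\varepsilon}$ is $\alpha$-stationary for some smooth radial function~$f_\varepsilon$ satisfying
$$
|f_\varepsilon(x)|\le C|\varepsilon|(1+|x|)^{-1/2}\qquad\mbox{and}\qquad|f_\varepsilon(x)-\varepsilon J_0(\xi_0|x|)|\le C|\varepsilon|^3.
$$
For small~$\varepsilon\ne0$, every component of~$\partial G_{f_\varepsilon}$ is thus a bounded, non-affine entire graph.
\end{theorem}

Both results come from the attraction between sheets that makes nonlocal catenoids grow linearly in~\cite{DDPW,CV}. The classical helicoid can also be deformed, along its associate family. There, however, the two staircases move in opposite directions at the logarithmic rate of the catenoid, and so they cross. In the nonlocal case each sheet is attracted by its two neighbors. Far from the axis, the equation for the displacement then behaves like the Helmholtz equation~$\Delta f+\xi_0^2f=0$ rather than like~$\Delta f=0$. Its radial solutions oscillate and decay, and the surface stays embedded.

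We do not claim that~$\mathcal F$ is a curve, and we do not follow it far from the helicoid.

\section{Proof of Theorems~\ref{main} and~\ref{graphs}}

\noindent
There are three difficulties. First, zero lies inside the essential spectrum of the linearized operator, so the usual bifurcation theorems do not apply. Second, the decay~$|x|^{-1/2}$ of radial waves is critical for the cubic nonlinearity, and no contraction is available in the natural norm. We deal with this through an almost conserved energy, in the spirit of the radial theory of nonlinear Helmholtz equations, see e.g.~\cite{MMP}. Third, we do not know that the linearized operator is surjective. We only compute its index, and then use the Borsuk--Ulam theorem.

Throughout, $0<\alpha<\beta<1$ are fixed, $\gamma:=\beta-\alpha$, $K(Z):=|Z|^{-3-\alpha}$ and~$\langle t\rangle:=(1+|t|^2)^{1/2}$. Constants depend only on~$\alpha$, $\beta$ and the choice of the cut-off functions. We fix a smooth~$\phi:[0,\infty)\to[0,1]$, equal to~$1$ on~$[0,1/2]$ and to~$0$ on~$[1,\infty)$, and we set~$\phi_R(t):=\phi(|t|/R)$ and~$\phi_\infty:=1$.

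For~$\lambda\ge0$, we let~$\X_\lambda$ and~$\Y_\lambda$ be the Banach spaces of even functions on~$\R$ with norms
$$
\|f\|_{\X_\lambda}:=\sup_{t}\,\langle t\rangle^\lambda\|f\|_{C^{1,\beta}([t-1,t+1])},\qquad
\|f\|_{\Y_\lambda}:=\sup_{t}\,\langle t\rangle^\lambda\|f\|_{C^{\gamma}([t-1,t+1])}.
$$
We identify even functions on~$\R$ with radial functions on~$\R^2$. The corresponding two-dimensional norms are equivalent to these.

\subsection{The curvature of the perturbed surfaces}

At~$a=0$, the Jacobian of~$\Xi$ is~$w(t):=t\sigma(t)+\zeta(t)>0$. For~$|t|\ge1$ we have~$\Xi=(ite^{i\theta},\theta\pm a)$, with Jacobian~$|t|$. By screw invariance and the tubular neighborhood theorem, there is therefore~$a_0\in(0,1)$ such that~$\Xi$ is a diffeomorphism of~$\R^2\times(-a_0,a_0)$ onto a neighborhood of~$\Sigma_0$. In this neighborhood, the set~$E_0:=\{{\rm Re}(e^{-iz}x)<0\}$ is given by~$a<0$.

For~$f$ small in~$\X_0$, let~$E_f$ be the set which is given by~$a<f(t)$ in this neighborhood and agrees with~$E_0$ outside. Then~$\partial E_f=\Sigma_f$ is properly embedded and diffeomorphic to~$\R^2$. We define
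$$
\HH(f)(t):=H_\alpha[E_f]\big(\Xi(t,0,f(t))\big),\qquad
\GG(f)(x):=H_\alpha[G_f]\Big(x,\frac\pi2+f(x)\Big).
$$
By symmetry, it suffices to solve~$\HH(f)=0$ and~$\GG(f)=0$.

The half-turn~$(x,z)\mapsto(\bar x,-z)$ preserves~$E_0$ and sends~$\Xi(t,\theta,a)$ to~$\Xi(-t,-\theta,a)$. Hence~$\HH(f)$ is an even function. The half-turn~$(x,z)\mapsto(-\bar x,-z)$ exchanges the two sides of~$\Sigma_0$ and sends~$\Xi(t,\theta,a)$ to~$\Xi(t,-\theta,-a)$. Hence~$\HH(-f)=-\HH(f)$. Likewise~$\GG(-f)=-\GG(f)$, since the complement of~$G_f$ is a translate of~$G_{-f}$. These symmetries hold with any radial kernel in place of~$K$.

\begin{proposition}\label{nonlin}
The maps~$\HH$ and~$\GG$ are smooth from a neighborhood of~$0$ in~$\X_0$ to~$\Y_0$. Their differentials~$L$ and~$L_\infty$ at~$0$ satisfy
\begin{equation}\label{LL}
L-L_\infty:\X_0\to\Y_2\quad\mbox{is bounded}.
\end{equation}
Let~$N$ be either~$\HH-L$ or~$\GG-L_\infty$. If~$\delta$ is small and~$\|f\|_{\X_{1/2}},\|g\|_{\X_{1/2}}\le\delta$, then
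\begin{gather}
\|N(f)-N(g)\|_{\Y_{1+\lambda}}\le C\delta^2\|f-g\|_{\X_\lambda}\quad\mbox{for all }\lambda\in[0,1/2],\label{lip}\\
\left|\int_1^r t\,\phi_R(t)\,N(f)(t)\,f'(t)\,dt\right|\le C\delta^4\quad\mbox{for all }r,R\ge1.\label{flux}
\end{gather}
\end{proposition}

\begin{remark}
From~\eqref{lip} alone, the integrand in~\eqref{flux} is only~$O(\delta^4/t)$. The cancellation in~\eqref{flux} reflects the variational nature of the equation and its approximate invariance under radial translations.
\end{remark}

\begin{proof}[Proof of Proposition~\ref{nonlin}]
For a small~$\rho_0\in(0,a_0)$, we split~$K=K^\flat+K^\sharp$, with~$K^\flat(Z):=\phi(|Z|/\rho_0)K(Z)$. The same superscripts denote the corresponding parts of all our operators.

\medskip\noindent\emph{Step 1: short-range interactions.}
The desingularization by polar coordinates used here is similar to that of~\cite{CFW}. Let~$X=\Xi(t,0,a)$, with~$|a|\le a_0/4$. If~$\rho_0$ is small, independently of~$t$, the ball~$B_{\rho_0}(X)$ is covered by the coordinates
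$$
Y=\Xi\Big(t+\rho\omega_1,\ \frac{\rho\omega_2}{w(t)},\ a+\rho b\Big),\qquad\rho\in[0,1),\quad\omega\in\mathbb S^1,\quad|a+\rho b|<a_0.
$$
Since~$(Y-X)/\rho$ is smooth and does not vanish, we have
$$
K^\flat(Y-X)\,dY=\rho^{-1-\alpha}\,k(t,a,\rho,\omega,b)\,db\,d\omega\,d\rho,
$$
where~$k$ is smooth for~$\rho\in[0,1]$ and~$|b|\le a_0/4$. At~$\rho=0$, it is even in~$(\omega,b)$.

We compare~$E_f$ with the set~$E_a$ associated with the constant~$a=f(t)$. This gives~$\HH^\flat(f)(t)=h(t,f(t))+\mathcal I_k(f)(t)$, where
\begin{equation}\label{Ik}
\mathcal I_k(f)(t):=-2\int_0^1\frac{d\rho}{\rho^{1+\alpha}}\int_{\mathbb S^1}\!d\omega\int_0^{q}k(t,f(t),\rho,\omega,b)\,db,
\quad q:=\omega_1\!\int_0^1f'(t+\tau\rho\omega_1)\,d\tau.
\end{equation}
Here we computed the principal value by removing~$\{\rho<\varepsilon\}$ instead of a ball. This is legitimate: $\chi_{E_f}-\chi_{E_a}$ is odd about~$X$ up to a set of relative measure~$O(\rho^\beta)$, so the two truncations differ by~$O(\varepsilon^\gamma)$.

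The term~$h(t,a)$ is the short-range curvature of the smooth surface~$\partial E_a$. It is a smooth function, as one sees by writing this surface as a graph over its tangent plane. It vanishes for~$|t|\ge2$, where~$E_a$ is locally a translate of~$E_0$.

Let~$\mathfrak g(\rho,t)$ be the double integral in~$(\omega,b)$ in~\eqref{Ik}. By parity, $\mathfrak g(0,t)=0$. The map~$f\mapsto q$ is linear and bounded from~$C^{1,\beta}$ to~$C^\beta$, jointly in all variables, and composition with a smooth function is a smooth operation in~$C^\beta$. Hence~$f\mapsto\mathfrak g$ is smooth from~$C^{1,\beta}$ to~$C^\beta$. Moreover, splitting at~$\rho=|t-t'|$,
$$
\int_0^1\frac{|\mathfrak g(\rho,t)-\mathfrak g(\rho,t')|}{\rho^{1+\alpha}}\,d\rho
\le2\|\mathfrak g\|_{C^\beta}\int_0^1\frac{\min\{\rho,|t-t'|\}^\beta}{\rho^{1+\alpha}}\,d\rho\le C\|\mathfrak g\|_{C^\beta}|t-t'|^\gamma.
$$
So~$\mathcal I_k$ is smooth from a small ball of~$C^{1,\beta}([t-2,t+2])$ to~$C^\gamma([t-1,t+1])$, and each of its derivatives is bounded by a constant times a~$C^j$ norm of~$k$. The same argument, in Cartesian coordinates, applies to~$\GG^\flat$.

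For~$t\ge2$ the kernels are explicit. For~$\kappa_1,\kappa_2\in[0,1/2]$, set
\begin{gather*}
D:=\omega_1^2+(1+\kappa_1\rho\omega_1)\Big(\frac{2\sin(\kappa_1\rho\omega_2/2)}{\kappa_1\rho}\Big)^2+(\kappa_2\omega_2+b)^2,\\
k_{\kappa_1,\kappa_2}:=(1+\kappa_1\rho\omega_1)\,\phi\big(\rho\sqrt D/\rho_0\big)\,D^{-\frac{3+\alpha}2}.
\end{gather*}
This is smooth in all variables, including~$\kappa_1$ and~$\kappa_2$. The operator~$\mathcal I_{k_{\kappa_1,\kappa_2}}$ is odd, as the substitution~$(\omega_2,b)\mapsto(-\omega_2,-b)$ shows. On~$[2,\infty)$ we have~$k=k_{1/t,1/t}$ for~$\HH^\flat$, while polar coordinates in~$\R^2$ give~$\GG^\flat=\mathcal I_{k_{1/t,0}}$. In particular, the bounds above are uniform in~$t$.

The linearization of~\eqref{Ik} involves only the values of~$k$ at~$b=0$, and these are even in~$\kappa_2$. So the two linearized kernels differ by~$O(t^{-2})$, with all derivatives, and
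\begin{equation}\label{flatdiff}
L^\flat-L^\flat_\infty:\X_0\to\Y_2\quad\mbox{is bounded}.
\end{equation}
Since~$\HH^\flat$ and~$\GG^\flat$ are odd and smooth, Taylor's formula gives
$$
\|N^\flat(f)-N^\flat(g)\|_{C^\gamma([t-1,t+1])}\le C\big(\|f\|^2+\|g\|^2\big)\|f-g\|,
$$
with the norms of~$C^{1,\beta}([t-2,t+2])$ on the right. This proves~\eqref{lip} for~$N^\flat$.

\medskip\noindent\emph{Step 2: long-range interactions.}
Let~$X=\Xi(t,0,f(t))$ and let~$\mathcal J$ be the Jacobian of~$\Xi$. Then
\begin{equation}\label{sharp}
\HH^\sharp(f)(t)=H^\sharp_\alpha[E_0](X)-2\int_\R dt'\int_0^{f(t')}da\ \mathcal J(t',a)\int_\R K^\sharp\big(X-\Xi(t',\theta,a)\big)\,d\theta.
\end{equation}
The first term is a smooth function of~$X$. For bounded~$X$, the product of~$\mathcal J$ and the last integral is~$O(\langle t'\rangle^{-1-\alpha})$, with all its derivatives in~$(X,a)$. So~$\HH^\sharp$ is smooth from a small ball of~$\Y_0$ to~$C^\gamma([-4,4])$.

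To treat large~$t$, we set, for~$v\in\R^2$ and~$\tau\in\R$,
$$
\KK(v,\tau):=\sum_{j\in\Z}K(v,\tau+2\pi j),
$$
and define~$\KK^\sharp$ similarly. These kernels are radial in~$v$, and even in~$\tau$ about both~$0$ and~$\pi$. By Poisson's summation formula, $\KK^\sharp(v,\tau)=K_0(v)+\KK_1(v,\tau)$. Here~$K_0$ is smooth and equals a multiple of~$|v|^{-2-\alpha}$ for~$|v|\ge\rho_0$, while~$\KK_1$ and its derivatives decay faster than any power of~$|v|$.

Let~$t\ge2$, $x:=it$ and~$\psi(y):=\arg(y/x)\in(-\pi,\pi]$, and define
$$
\mathcal T_\psi(f)(x):=2\int_{\R^2}\bigg\{\int_0^{f(x)-f(y)}\!\!\KK^\sharp(x-y,\tau-\psi)\,d\tau-\int_0^{f(x)+f(y)}\!\!\KK^\sharp(x-y,\tau-\psi+\pi)\,d\tau\bigg\}dy.
$$
We claim that
\begin{equation}\label{Tpsi}
\HH^\sharp(f)=\mathcal T_\psi(f)+\mathcal R(f)\quad\mbox{on }[2,\infty),\qquad\GG^\sharp(f)=\mathcal T_0(f),
\end{equation}
where~$\mathcal R$ is smooth from a small ball of~$\Y_0$ to~$C^\gamma([t-1,t+1])$, with all derivatives of size~$O(t^{-2-\alpha})$.

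Indeed, $E_0$ meets the vertical line over~$y$ in~$(\psi-\pi,\psi)+2\pi\Z$. Differentiating in the height of~$X=(x,f(x))$, we find
$$
H^\sharp_\alpha[E_0](X)=2\int_{\R^2}\int_0^{f(x)}\big\{\KK^\sharp(x-y,\tau-\psi)-\KK^\sharp(x-y,\tau-\psi+\pi)\big\}\,d\tau\,dy.
$$
With the substitution~$y=it'e^{i\theta}$, the region~$|t'|\ge1$ contributes to~\eqref{sharp} the term
$$
-2\int_{\{|y|\ge1\}}\int_0^{f(y)}\big\{\KK^\sharp(x-y,f(x)-\psi-a)+\KK^\sharp(x-y,f(x)-\psi+\pi+a)\big\}\,da\,dy.
$$
If the last integral is extended to all of~$\R^2$, the sum of the two displays is~$\mathcal T_\psi(f)$. Thus~$\mathcal R$ consists of two integrals, over~$|t'|<1$ and over~$|y|<1$, whose kernels are~$O(t^{-2-\alpha})$ with their derivatives in~$(t,f(t),a)$. The same computation with~$\psi=0$ gives the formula for~$\GG^\sharp$, at every~$x\in\R^2$. This proves the claim.

Reflecting~$y$ across the line~$\R x$ changes only the sign of~$\psi$. We may therefore average the kernels in~$\mathcal T_\psi$ over~$\pm\psi$, which makes them even in~$\tau$. In particular~$\mathcal T_\psi$ is odd, and hence so is~$\mathcal R$.

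The kernel~$K_0$ contributes to~$\mathcal T_\psi$ only the linear term~$-4K_0*f$, which is independent of~$\psi$. The nonlinear part of~$\mathcal T_\psi$ is thus an integral of a smooth function of~$(f(x),f(y))$, vanishing to third order and rapidly decaying in~$x-y$. Since~$\langle y\rangle^{-1}\le C\langle x-y\rangle\langle x\rangle^{-1}$, we obtain~\eqref{lip} for~$N^\sharp$.

Finally, $|\psi|\le C|x-y|/t$ for all~$y$. By evenness, the linearized kernels of~$\mathcal T_\psi$ and~$\mathcal T_0$ then differ by~$t^{-2}$ times a rapidly decaying function of~$x-y$. The same holds for their derivatives in~$t$, as~$\psi$ does not depend on~$t$. Hence
\begin{equation}\label{sharpdiff}
L^\sharp-L^\sharp_\infty:\Y_0\to\Y_2\quad\mbox{and}\quad L_\infty^\sharp:\Y_0\to\Y_0\quad\mbox{are bounded}.
\end{equation}
Together with~\eqref{flatdiff}, this proves~\eqref{LL}.

\medskip\noindent\emph{Step 3: proof of~\eqref{flux}.}
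We write~$\hat f:=f(t+v_1)$, and similarly for other functions of~$t$. We set
\begin{gather*}
n_-(v,a):=\int_0^a\big(\KK(v,\tau)-\KK(v,0)\big)\,d\tau,\qquad n_+(v,a):=\int_0^a\big(\KK(v,\pi+\tau)-\KK(v,\pi)\big)\,d\tau,\\
N_0(f)(t):=2\,\PV\int_{\R^2}\big\{n_-(v,f-\hat f)-n_+(v,f+\hat f)\big\}\,dv.
\end{gather*}
The short-range part of~$N_0$ is the nonlinear part of~$\mathcal I_{k_{0,0}}$. By Step~1, it differs from~$N^\flat(f)$ by~$O(\delta^3t^{-5/2})$.

The long-range part of~$N_0$ is obtained from the nonlinear part of~$\mathcal T_\psi$ by replacing~$\psi$ with~$0$ and~$|y|$ with~$t+v_1$, where~$v=y-x$ and~$v_1$ is its component along~$x$. Both replacements are of size~$O(\langle v\rangle^2/t)$. By the rapid decay of~$\KK_1$, they produce an error~$O(\delta^3t^{-5/2})$. Taking~$\mathcal R$ into account, we get
$$
|N(f)(t)-N_0(f)(t)|\le C\delta^3t^{-2}\quad\mbox{for }t\ge1.
$$
So it suffices to prove~\eqref{flux} for~$N_0$.

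Let~$W_\pm(v,a):=\int_0^an_\pm(v,\tau)\,d\tau$ and~$\Theta(v):=|v|^{-2-\alpha}\langle v\rangle^{-10}$. For~$|v|\le1$ we have~$|n_-(v,a)|\le C|a|^3|v|^{-5-\alpha}$ and~$|f-\hat f|\le C\delta|v|\langle t\rangle^{-1/2}$, while~$n_+$ is smooth. For~$|v|\ge1$, the functions~$n_\pm$ involve only~$\KK_1$. Therefore
\begin{equation}\label{nW}
|n_\pm(v,f\pm\hat f)|\le C\delta^3\langle t\rangle^{-3/2}\,\Theta(v),\qquad|W_\pm(v,f\pm\hat f)|\le C\delta^4\langle t\rangle^{-2}\,|v|\,\Theta(v).
\end{equation}
The weight~$\varpi(t):=t\phi_R(t)\chi_{[1,r]}(t)$ has bounded variation, and~$\int\langle t\rangle^{-2}\,|d\varpi|\le C$ uniformly in~$r$ and~$R$. Consequently
$$
\int_\R\langle t\rangle^{-2}|\varpi-\hat\varpi|\,dt\le C|v|\langle v\rangle^2.
$$
The function~$n_-$ is odd in~$a$. Symmetrizing under~$(t,v)\mapsto(t+v_1,-v)$, we find, for every~$\varepsilon>0$,
\begin{multline*}
2\int_{\{|v|>\varepsilon\}}\int_\R\varpi f'\,n_\pm(v,f\pm\hat f)\,dt\,dv\\
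=\int_{\{|v|>\varepsilon\}}\int_\R\Big\{\varpi\,\partial_t\big[W_\pm(v,f\pm\hat f)\big]\mp(\varpi-\hat\varpi)\,\hat f'\,n_\pm(v,f\pm\hat f)\Big\}\,dt\,dv.
\end{multline*}
We integrate the first term by parts in~$t$ and use~\eqref{nW}. The right-hand side is then at most~$C\delta^4\int_{\R^2}|v|\langle v\rangle^3\Theta(v)\,dv$, and this integral converges because~$\alpha<1$. By Step~1, the principal value defining~$N_0(f)$ converges locally uniformly in~$t$. Letting~$\varepsilon\to0$ gives~\eqref{flux}.
\end{proof}

\subsection{The linearized operators}

By the formulas above,
$$
L_\infty f(x)=2\,\PV\int_{\R^2}\big\{\KK(x-y,0)\big(f(x)-f(y)\big)-\KK(x-y,\pi)\big(f(x)+f(y)\big)\big\}\,dy.
$$
This is the Fourier multiplier~$p(D)$ with radial symbol
$$
p(\xi)=2\sum_{j\in\Z}\int_{\R^2}K(v,\pi j)\big(1-\cos(\xi\cdot v)\big)\,dv-4\int_{\R^2}\KK(v,\pi)\,dv.
$$
Clearly~$p(0)<0$, and~$p(\xi)\to+\infty$ as~$|\xi|\to\infty$. The kernel~$K$ is a superposition of Gaussians with positive weights, and
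$$
\int_{\R^2}e^{-\tau|v|^2}\big(1-\cos(\xi\cdot v)\big)\,dv=\frac\pi\tau\Big(1-e^{-|\xi|^2/(4\tau)}\Big).
$$
So the radial derivative of~$p$ is positive away from~$0$. It follows that~$p$ vanishes on a single circle~$|\xi|=\xi_0>0$, and to first order. We set
$$
\ell(\xi):=\frac{p(\xi)}{|\xi|^2-\xi_0^2},\qquad c_0:=\frac1{\ell(\xi_0)},\qquad m(\xi):=\frac1{p(\xi)}-\frac{c_0}{|\xi|^2-\xi_0^2}.
$$
For~$(\mu,F)$ in the space~$\mathcal Z:=\R\times\Y_{5/4}$, we define~$T(\mu,F):=u+m(D)F$, where~$u$ is the radial solution of
\begin{equation}\label{bessel}
-\Delta u-\xi_0^2u=c_0F\quad\mbox{in }\R^2,\qquad u(0)=\mu.
\end{equation}

\begin{proposition}\label{lin}
The operator~$m(D):\Y_\lambda\to\X_\lambda$ is bounded for~$\lambda\in[0,2]$. The operator~$T$ is injective, it is bounded from~$\mathcal Z$ to~$\X_{1/4}$ and from~$\R\times\Y_2$ to~$\X_{1/2}$, and~$L_\infty T(\mu,F)=F$. Moreover,
$$
LT:\mathcal Z\to\Y_{5/4}\quad\mbox{is a Fredholm operator of index }1.
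$$
\end{proposition}

\begin{proof}
We use the following standard fact, see~\cite[Chapter~VI]{S}. A multiplier in the symbol class~$S^\nu_{1,0}$ maps~$C^r$ boundedly into~$C^{r-\nu}$ when~$r$ and~$r-\nu$ are positive non-integers, with norm controlled by finitely many seminorms of the symbol. Since its kernel decays rapidly, the same holds with the weights~$\langle x\rangle^\lambda$.

\medskip\noindent\emph{Step 1: the operator~$T$.}
The symbol of~$L_\infty^\flat$ is~$p^\flat(\xi)=2\int K^\flat(v,0)(1-\cos(\xi\cdot v))\,dv$. It is smooth and non-negative. For large~$|\xi|$, it equals a positive multiple of~$|\xi|^{1+\alpha}$, plus a constant, plus a rapidly decreasing function.

The difference~$p-p^\flat$ is a constant plus the Fourier transform of~$-4K_0$ and of a Schwartz function. Hence~$m$ is smooth away from~$0$ and is a symbol of order~$-1-\alpha$ at infinity. Near the origin, $|\partial^j(m(\xi)-m(0))|\le C_j|\xi|^{\alpha-|j|}$.

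The low-frequency part of~$m$ thus has a smooth kernel which is~$O(\langle x\rangle^{-2-\alpha})$, with all its derivatives. Convolution with such a kernel preserves the decay~$\langle x\rangle^{-\lambda}$ for~$\lambda\le2$. The high-frequency part is covered by the fact recalled above. This proves the claim on~$m(D)$. In the same way, $\ell(D)$ has an integrable kernel.

By variation of constants and the asymptotics of Bessel functions, the solution of~\eqref{bessel} satisfies
$$
|u(t)|+|u'(t)|\le C\langle t\rangle^{-1/2}\Big(|\mu|+\int_0^t\langle\tau\rangle^{1/2}|F(\tau)|\,d\tau\Big),
$$
and~$u''$ is estimated from the equation. This gives both bounds on~$T$.

All these multipliers are convolutions with a compactly supported distribution plus an integrable function, so they can be composed freely on bounded functions. Therefore
$$
L_\infty T(\mu,F)=c_0\ell(D)F+(pm)(D)F=F.
$$
If~$T(\mu,F)=0$, then~$F=0$, and so~$\mu J_0(\xi_0\,\cdot)=0$. Thus~$T$ is injective.

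\medskip\noindent\emph{Step 2: the short-range part of~$L$.}
Let~$\Lambda$ be the one-dimensional multiplier with symbol~$p^\flat(\xi_1,0)$. We claim that
\begin{equation}\label{principal}
L^\flat=c(t)\Lambda+\mathcal E,
\end{equation}
where~$c$ is smooth, even and positive, $c=1+O(t^{-2})$ with all derivatives, and~$\mathcal E$ is bounded from~$C^{1,\gamma}$ to~$C^\gamma$ with any weight~$\langle t\rangle^\lambda$.

Indeed, by~\eqref{Ik},
$$
L^\flat f(t)=\partial_ah(t,0)f(t)+2\int_0^1\frac{d\rho}{\rho^{2+\alpha}}\int_{\mathbb S^1}k(t,0,\rho,\omega,0)\big(f(t)-f(t+\rho\omega_1)\big)\,d\omega.
$$
Let~$k_*(t,\omega):=k(t,0,0,\omega,0)$, which is positive and even in~$\omega$. Replacing the kernel with~$k_*(t,\omega)\phi(\rho/\rho_0)$ changes it by~$\rho$ times a smooth function, which gives an admissible contribution to~$\mathcal E$. After this replacement, the substitution~$s=\rho|\omega_1|$ turns the integral into
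$$
\int_0^\infty\frac{2f(t)-f(t+s)-f(t-s)}{s^{2+\alpha}}\,j(t,s)\,ds,\quad j(t,s):=\int_{\mathbb S^1}k_*(t,\omega)|\omega_1|^{1+\alpha}\phi\Big(\frac{s}{\rho_0|\omega_1|}\Big)d\omega.
$$
The operator~$\Lambda$ has the same form, with the function~$j_\infty(s)$ corresponding to~$k_*=1$. Let~$c(t):=j(t,0)/j_\infty(0)$. Then~$j-cj_\infty$ vanishes for~$s\ge\rho_0$ and is~$O(s^{2+\alpha})$, with its derivatives in~$t$. So it also contributes only to~$\mathcal E$. Finally, $k_*=(1+\omega_2^2/t^2)^{-(3+\alpha)/2}$ for~$t\ge2$, and~\eqref{principal} follows.

The symbols~$(p^\flat+M)^{-1}$ and~$M^{\alpha/(1+\alpha)}(p^\flat+M)^{-1}$ are bounded in~$S^{-1-\alpha}_{1,0}$ and~$S^{-1}_{1,0}$ respectively, uniformly in~$M\ge1$. Hence~$\mathcal E(\Lambda+M)^{-1}$ has small norm on~$\Y_\lambda$ when~$M$ is large. We fix~$M$ such that
\begin{equation}\label{P}
P:=L^\flat+Mc\quad\mbox{and}\quad P_\infty:=L^\flat_\infty+M\quad\mbox{are isomorphisms from }\X_\lambda\mbox{ to }\Y_\lambda
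\end{equation}
for~$\lambda\in\{0,1/4,5/4\}$. For~$P$ this follows from a Neumann series, and~$P_\infty$ is the two-dimensional multiplier with symbol~$p^\flat+M$.

\medskip\noindent\emph{Step 3: the index.}
Let~$f=T(\mu,F)$. Then~$F=P_\infty f+(L_\infty^\sharp-M)f$ and~$Lf=Pf+(L^\sharp-Mc)f$. Therefore
$$
Lf-PP_\infty^{-1}F=\big(L^\sharp-L^\sharp_\infty-M(c-1)\big)f-(P-P_\infty)P_\infty^{-1}(L_\infty^\sharp-M)f.
$$
By~\eqref{flatdiff}, \eqref{sharpdiff} and~\eqref{P}, the right-hand side is bounded as a map of~$f$ from~$\Y_0$ to~$\Y_2$. The embedding of~$\X_{1/4}$ into~$\Y_0$ is compact. So~$LT$ is a compact perturbation of the map~$(\mu,F)\mapsto PP_\infty^{-1}F$, which is onto~$\Y_{5/4}$ and has a one-dimensional kernel.
\end{proof}

\subsection{Construction of the solutions}

We treat the two theorems together. For Theorem~\ref{graphs}, read~$\GG$ and~$L_\infty$ in place of~$\HH$ and~$L$.

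Let~$A:=LT$ and~$V:=\ker A$. For~$\zz=(\mu,F)$ we have
\begin{equation}\label{AF}
A\zz=F+(L-L_\infty)T\zz.
\end{equation}
By~\eqref{LL}, this shows that~$\Y_{5/4}={\rm Ran}\,A+\Y_2$. We can thus choose a complement~$V'\subset\Y_2$ of the range of~$A$, and~$\dim V=\dim V'+1$.

Let~$\Pi$ be the projection onto~$V'$ along the range. Fix a closed complement of~$V$ in~$\mathcal Z$, and let~$Q$ be the bounded operator from~$\Y_{5/4}$ to this complement such that~$AQ=I-\Pi$. By~\eqref{AF} and Proposition~\ref{lin},
\begin{equation}\label{gain}
T:V\to\X_{1/2}\quad\mbox{and}\quad TQ:\Y_2\to\X_{1/2}\quad\mbox{are bounded}.
\end{equation}
Given~$\zz_0\in V$ and~$R\in[1,\infty]$, we consider the equation
\begin{equation}\label{fix}
f=T\big(\zz_0-Q[\phi_RN(f)]\big).
\end{equation}
When~$R=\infty$, its solutions satisfy~$\HH(f)=\Pi N(f)$.

\begin{proposition}\label{solve}
There exist~$\delta_0,\varepsilon_0,C_0>0$ such that, if~$\|\zz_0\|\le\varepsilon_0$, equation~\eqref{fix} with~$R=\infty$ has a unique solution~$f[\zz_0]$ with~$\|f[\zz_0]\|_{\X_{1/2}}\le\delta_0$. It satisfies
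$$
\|f[\zz_0]\|_{\X_{1/2}}\le C_0\|\zz_0\|,
$$
and the map~$\zz_0\mapsto f[\zz_0]\in\X_{1/4}$ is odd, Lipschitz continuous and injective.
\end{proposition}

\begin{proof}
\emph{Step 1: an a priori estimate, uniform in~$R$.}
Let~$R<\infty$ and let~$f$ solve~\eqref{fix}, with~$\delta:=\|f\|_{\X_{1/2}}$ and~$\varepsilon:=\|\zz_0\|$ small. Set~$\varepsilon_1:=\varepsilon+\delta^3$ and~$(\mu,F):=\zz_0-Q[\phi_RN(f)]$, so that~$f=u+m(D)F$ with~$u$ as in~\eqref{bessel}.

By~\eqref{lip}, we have~$\|N(f)\|_{\Y_{3/2}}\le C\delta^3$. Hence~$(\mu,F)$, $f$ and~$u$ have norms at most~$C\varepsilon_1$, the first in~$\mathcal Z$ and the others in~$\X_{1/4}$. By~\eqref{AF},
$$
F=-\phi_RN(f)+F_1,\qquad F_1:=\Pi[\phi_RN(f)]-(L-L_\infty)f,\qquad\|F_1\|_{\Y_2}\le C\varepsilon_1.
$$
It follows from Proposition~\ref{lin} that
\begin{equation}\label{fu}
\|f-u\|_{\X_{3/2}}\le C\|F\|_{\Y_{3/2}}\le C\varepsilon_1.
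\end{equation}

Let~$U(t):=\sqrt t\,u(t)$ and~$e:=(U')^2+\xi_0^2U^2$. By~\eqref{bessel},
$$
e'=-\frac{UU'}{2t^2}-2c_0\sqrt t\,U'F_1+2c_0\sqrt t\,U'\phi_RN(f).
$$
Set~$r_0:=\max\{1,1/\xi_0\}$ and~$e_*:=\sup_{t\ge r_0}e(t)$, which is finite by~\eqref{fu}. We integrate the last identity from~$r_0$ to an arbitrary~$r$.

We have~$e(r_0)\le C\varepsilon_1^2$. The first term contributes at most~$e_*/4$, and the second at most~$C\varepsilon_1\sqrt{e_*}$. For the third, \eqref{fu} gives
$$
\sqrt t\,U'=tu'+\frac u2=tf'+O\big((\delta+\varepsilon_1)\,t^{-1/2}\big).
$$
By~\eqref{flux} and the bound~$|N(f)|\le C\delta^3t^{-3/2}$, it contributes at most~$C\delta^3(\delta+\varepsilon_1)$.

Altogether, $\sqrt{e_*}\le C(\varepsilon+\delta^2)$. Estimating~$u''$ from~\eqref{bessel} and using~\eqref{fu} again, we conclude that~$\delta\le C(\varepsilon+\delta^2)$. Thus there are~$\delta_0,C_0>0$, independent of~$R$, such that
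\begin{equation}\label{apriori}
\|f\|_{\X_{1/2}}\le\delta_0\quad\mbox{implies}\quad\|f\|_{\X_{1/2}}\le C_0\|\zz_0\|.
\end{equation}
We choose~$\varepsilon_0$ small, with~$C_0\varepsilon_0<\delta_0$.

\medskip\noindent\emph{Step 2: existence.}
Let~$\mathcal B$ be the closed ball of radius~$\delta_0$ in~$\X_{1/2}$. It is a closed subset of~$\X_{1/4}$. By~\eqref{lip}, after decreasing~$\delta_0$ and~$\varepsilon_0$, the maps~$f\mapsto TQ[\phi_RN(f)]$ have Lipschitz constant at most~$1/2$ on~$\mathcal B$ for the norm of~$\X_{1/4}$.

Also, $\|(\phi_R-\phi_{R'})N(f)\|_{\Y_{5/4}}\le CR^{-1/4}$ for~$R\le R'$. So if~$f,\tilde f\in\mathcal B$ solve~\eqref{fix} with data~$(\zz_0,R)$ and~$(\tilde\zz_0,R')$, then
\begin{equation}\label{dep}
\|f-\tilde f\|_{\X_{1/4}}\le C\|\zz_0-\tilde\zz_0\|+CR^{-1/4},
\end{equation}
and the last term is absent if~$R=R'$.

Fix~$R<\infty$ and~$\|\zz_0\|\le\varepsilon_0$. Consider the set of~$\tau\in[0,1]$ for which~\eqref{fix} with datum~$\tau\zz_0$ has a solution in~$\mathcal B$. It contains~$0$, and it is closed by~\eqref{dep}.

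It is also open. Indeed, by~\eqref{apriori} such a solution~$f$ lies in the interior of~$\mathcal B$. Since~$\phi_R$ has compact support, \eqref{gain} shows that~\eqref{fix} is a smooth equation in~$\X_{1/2}$. Its linearization~$I+TQ[\phi_RN'(f)\,\cdot\,]$ is invertible on~$\X_{1/4}$ by a Neumann series. It is then invertible on~$\X_{1/2}$ too, because the second summand maps~$\X_{1/4}$ into~$\X_{1/2}$. So the implicit function theorem applies.

We thus obtain a solution~$f_R\in\mathcal B$ for~$\tau=1$. By~\eqref{dep}, $f_R$ converges in~$\X_{1/4}$ as~$R\to\infty$. The limit solves~\eqref{fix} with~$R=\infty$ and inherits the bound in~\eqref{apriori}.

Uniqueness and Lipschitz dependence follow from~\eqref{dep}, and oddness follows from uniqueness. Finally, $\zz_0$ is the component of~$T^{-1}f[\zz_0]$ in~$V$, which gives injectivity.
\end{proof}

We can now prove the two theorems.

\begin{proof}[Proof of Theorem~\ref{main}]
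We decrease~$\varepsilon_0$ so that the bound in Proposition~\ref{solve} implies the decay required in the statement. Let~$\overline B$ be the closed ball of radius~$\varepsilon_0$ in~$V$. The map
$$
\overline B\ni\zz_0\longmapsto\HH(f[\zz_0])=\Pi N(f[\zz_0])\in V'
$$
is odd and, by~\eqref{lip}, continuous. Let~$\mathcal S$ be its zero set and~$\mathcal S_0$ the connected component of~$0$ in~$\mathcal S$.

We claim that~$\mathcal S_0$ meets~$\partial B$. If not, since~$\mathcal S$ is compact, there is an open neighborhood~$O$ of~$0$, with closure inside~$B$, whose boundary does not meet~$\mathcal S$. The same is then true of the symmetric set~$O\cap(-O)$. But the Borsuk--Ulam theorem~\cite[Section~4]{D} states that a continuous odd map from the boundary of a bounded, symmetric, open neighborhood of~$0$ in~$\R^{d+1}$ to~$\R^d$ has a zero. As~$\dim V=\dim V'+1$, this is a contradiction.

Hence~$\mathcal F:=\{f[\zz_0]:\zz_0\in\mathcal S_0\}$ is compact and connected, contains~$0$, is not reduced to it, and consists of solutions of~$\HH(f)=0$.

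\medskip
Next we show that each~$f\in\mathcal F$ is smooth, by a bootstrap as in~\cite{BFV}. The quantity~$\HH^\flat(f)(t)=-\HH^\sharp(f)(t)$ is the value at~$\Xi(t,0,f(t))$ of a function on~$\R^3$ with bounded derivatives of every order. Formula~\eqref{Ik} and the invertibility of~$P$ do not use the evenness of~$f$, and all derivatives in~$t$ of~$h$ and~$k$ are bounded.

So the difference quotients~$f_\tau:=(f(\cdot+\tau)-f)/\tau$ satisfy~$(P+B_\tau)f_\tau=F_\tau$. Here~$F_\tau$ is bounded in~$C^\gamma(\R)$, and~$B_\tau:C^{1,\beta}(\R)\to C^\gamma(\R)$ has norm at most~$C(\varepsilon_0+|\tau|)$. If~$\varepsilon_0$ is small, it follows that~$f\in C^{2,\beta}(\R)$. Each derivative of the equation has the same leading operator, and so by induction~$f\in C^\infty(\R)$.

\medskip
It remains to discuss similarities. Let~$f\in\mathcal F$, and let~$X\mapsto\mathbf v+\boldsymbol\omega\times X$ be a Killing field tangent to~$\Sigma_f$. As~$t\to+\infty$, the unit normal at~$\Xi(t,\theta,f(t))$ is~$\pm e_3+O(t^{-1/2})$. Dividing the tangency condition by~$t$ and letting~$t\to+\infty$, for each~$\theta$, we see that~$\boldsymbol\omega$ is vertical.

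Subtracting a multiple of the generator of~$S_\theta$, we are left with a constant tangent field. It is horizontal, by the same limit. It is then zero, since the normal is not everywhere vertical and its horizontal part takes all directions under~$S_\theta$.

Thus~$\{S_\theta\}$ is the identity component of the group of Euclidean symmetries of~$\Sigma_f$. In particular, $\Sigma_f$ is not a plane, and a similarity taking~$\Sigma_f$ to~$\Sigma_g$ must preserve the axis and the pitch of~$\{S_\theta\}$. It is therefore an isometry. After composition with some~$S_\theta$, it restricts to an orthogonal map of the plane~$\{z=0\}$.

The section of~$\Sigma_f$ by this plane is the curve~$t\mapsto e^{-if(t)\sigma(t)}(it+f(t)\zeta(t))$, whose asymptotic directions are~$\pm i$. The same holds for~$g$, so the orthogonal map is one of~$x\mapsto\pm x$ and~$x\mapsto\pm\bar x$. These maps send the curve of~$f$ to that of~$f$ or of~$-f$. Hence~$g=\pm f$.

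Since every helicoid is similar to~$\Sigma_0$, and a connected subset of a Banach space with more than one point has at least the cardinality of the continuum, the last assertion of the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{graphs}]
Fix any~$\beta\in(\alpha,1)$. In this case~$A(\mu,F)=F$, so that~$V=\R\times\{0\}$ and~$V'=\{0\}$. The function~$f_\varepsilon:=f[(\varepsilon,0)]$ given by Proposition~\ref{solve} thus solves~$\GG(f_\varepsilon)=0$, with~$\|f_\varepsilon\|_{\X_{1/2}}\le C_0|\varepsilon|$.

Since~$T(\varepsilon,0)=\varepsilon J_0(\xi_0\,\cdot)$, we deduce from~\eqref{fix} and~\eqref{lip} that
$$
\|f_\varepsilon-\varepsilon J_0(\xi_0\,\cdot)\|_{\X_{1/4}}\le C|\varepsilon|^3.
$$
Smoothness follows as in the previous proof, taking difference quotients in~$\R^2$ and using~$P_\infty$ in place of~$P$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BFV} B. Barrios, A. Figalli, E. Valdinoci, \emph{Bootstrap regularity for integro-differential operators and its application to nonlocal minimal surfaces}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 13 (2014), 609--639.

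\bibitem{CFW} X. Cabr\'e, M. M. Fall, T. Weth, \emph{Delaunay hypersurfaces with constant nonlocal mean curvature}, J. Math. Pures Appl. 110 (2018), 32--70.

\bibitem{CRS} L. Caffarelli, J.-M. Roquejoffre, O. Savin, \emph{Nonlocal minimal surfaces}, Comm. Pure Appl. Math. 63 (2010), 1111--1144.

\bibitem{CDD} E. Cinti, J. D\'avila, M. del Pino, \emph{Solutions of the fractional Allen--Cahn equation which are invariant under screw motion}, J. Lond. Math. Soc. (2) 94 (2016), 295--313.

\bibitem{CM} T. H. Colding, W. P. Minicozzi II, \emph{The space of embedded minimal surfaces of fixed genus in a 3-manifold IV; locally simply connected}, Ann. of Math. (2) 160 (2004), 573--615.

\bibitem{CT} M. Cozzi, J. Thompson, \emph{A half-space theorem for nonlocal minimal surfaces}, arXiv:2604.27628.

\bibitem{CV} M. Cozzi, E. Valdinoci, \emph{On the growth of nonlocal catenoids}, Atti Accad. Naz. Lincei Rend. Lincei Mat. Appl. 31 (2020), 237--248.

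\bibitem{DDPW} J. D\'avila, M. del Pino, J. Wei, \emph{Nonlocal $s$-minimal surfaces and Lawson cones}, J. Differential Geom. 109 (2018), 111--175.

\bibitem{D} K. Deimling, \emph{Nonlinear functional analysis}, Springer, Berlin, 1985.

\bibitem{DPW} M. del Pino, J. Wei, \emph{Minimality of the Simons cone and entire minimal graphs for the fractional perimeter}, arXiv:2612.00928.

\bibitem{GNT} C. Gambicchia, M. Novaga, M. Talluri, \emph{Rotationally symmetric fractional minimal surfaces}, arXiv:2611.32252.

\bibitem{MMP} R. Mandel, E. Montefusco, B. Pellacci, \emph{Oscillating solutions for nonlinear Helmholtz equations}, Z. Angew. Math. Phys. 68 (2017), Paper No.~121.

\bibitem{MR} W. H. Meeks III, H. Rosenberg, \emph{The uniqueness of the helicoid}, Ann. of Math. (2) 161 (2005), 727--758.

\bibitem{S} E. M. Stein, \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press, Princeton, 1993.

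\bibitem{T} J. Thompson, \emph{Stable, $s$-minimal cones in $\R^3$ are flat}, arXiv:2612.44703.

\end{thebibliography}

\end{document}
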